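\documentclass[11pt,a4paper]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bsa}{{\boldsymbol{a}}}
\newcommand{\bsm}{{\boldsymbol{m}}}
\newcommand{\tm}{{\tilde{\boldsymbol{m}}}}
\newcommand{\bst}{{\boldsymbol{t}}}
\newcommand{\tlt}{{\tilde{\boldsymbol{t}}}}
\newcommand{\bsw}{{\boldsymbol{w}}}
\newcommand{\bsx}{{\boldsymbol{x}}}
\newcommand{\bsz}{{\boldsymbol{z}}}
\newcommand{\bszero}{{\boldsymbol{0}}}
\newcommand{\bsgamma}{{\boldsymbol{\gamma}}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calR}{\mathcal{R}}
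\newcommand{\calV}{\mathcal{V}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\setu}{\mathfrak{u}}
\newcommand{\setv}{\mathfrak{v}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\SL}{\mathrm{SL}}

\title{Lattice rules for periodic functions with unknown smoothness:\\ improving Bakhvalov's bound by a power of the logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ebert, Kritzer, Nuyens and Osisiogu constructed rank-$1$ lattice rules in dimension $s$ whose worst-case error is $O(N^{-\alpha}(\ln N)^{\alpha(s+1)})$ for all smoothness parameters $\alpha>1$ at once. For $s\ge3$, the smallest known exponent of the logarithm for such rules is $\alpha(s-1)$, obtained by Bakhvalov in 1959. We lower it to $\alpha(s-1)-(\alpha-1)/5$ for every $s\ge3$, with a single generating vector for all $\alpha>1$ and all weights. The same vector has Zaremba index at least of order $N/(\ln N)^{s-6/5}$, compared with the classical $N/(\ln N)^{s-1}$. The number of points is a product of two primes and can be taken in any interval $[X/2,X]$ with $X$ large. The vector can be chosen to have arbitrarily many further components, with dimension-independent error bounds in weighted spaces. The proof is probabilistic and uses expansion in $\SL_2(\F_p)$.
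\end{abstract}

\section{Introduction}\label{sec:intro}

We consider numerical integration by a \emph{rank-$1$ lattice rule} with $N$ points and \emph{generating vector} $\bsz\in\Z_N^s$,
\[
 I(f):=\int_{[0,1]^s}f(\bsx)\,\mathrm d\bsx
 \quad\approx\quad
 Q_N(f,\bsz):=\frac1N\sum_{k=0}^{N-1}f\left(\left\{\frac{k\bsz}{N}\right\}\right).
\]
The integrand belongs to the weighted space $E^\alpha_{s,\bsgamma}$ of periodic functions of smoothness $\alpha>1$. The \emph{worst-case error} $e_{N,s,\alpha,\bsgamma}(\bsz)$ is the supremum of $|I(f)-Q_N(f,\bsz)|$ over the unit ball of this space. We ask how small it can be made by a vector $\bsz$ that is chosen without knowing $\alpha$.

Ebert, Kritzer, Nuyens and Osisiogu \cite{EKNO} gave two component-by-component algorithms for this task, for prime $N$ and for powers of two. Their main results (Theorems 7 and 10 and Corollaries 1 and 2 there) bound the error, for all $\alpha>1$ simultaneously, by $O(N^{-\alpha}(\ln N)^{\alpha(s+1)})$ in fixed dimension. Under a summability condition on the weights they also give $O(N^{-\alpha+\delta})$ independently of the dimension. Later work treats general weights \cite{Kri}, the stability of the standard construction under changes of the parameters \cite{DG}, and medians of random lattice rules \cite{GL}.

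In fixed dimension, the benchmark is much older. Bakhvalov \cite{Bak} showed for prime $N$ that there are generating vectors with
\begin{equation}\label{eq:bak}
 e_{N,s,\alpha,\bsgamma}(\bsz)=O\big(N^{-\alpha}(\ln N)^{\alpha(s-1)}\big);
\end{equation}
see \cite[Chapter 5]{Nie} for the classical theory and \cite{Ill1,Ill2} for recent work around this estimate. The companion result for the Zaremba index, defined in Section~\ref{sec:space}, is
\begin{equation}\label{eq:zar}
 \rho(\bsz,N)\ge c_s\,N/(\ln N)^{s-1};
\end{equation}
see \cite{Zar} and \cite[Section 4.2]{DPSUY}. No cubature rule has an error of smaller order than $N^{-\alpha}(\ln N)^{s-1}$ \cite{Sha}. This order is attained by Frolov's rules \cite{Fro}, which are not of the above form, and for $s=2$ by the Fibonacci lattice rules. Also for $s=2$, Moshchevitin, Murphy and Shkredov \cite{MMS} improved \eqref{eq:zar} by a factor $\ln\ln N$ for prime $N$, and proofs of Zaremba's conjecture have been given in the preprints \cite{Shk,Zha}, which we do not use. For $s\ge3$, to the best of our knowledge, the exponents in \eqref{eq:bak} and \eqref{eq:zar} have not been lowered along any sequence of $N$, even with $\bsz$ depending on $\alpha$.

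We lower both exponents. Our main result, Theorem~\ref{thm:main}, provides for every $s\ge3$ a generating vector with
\[
 \rho(\bsz,N)\ge \frac{c_s\,N}{(\ln N)^{s-6/5}}
 \qquad\text{and}\qquad
 e_{N,s,\alpha,\bsgamma}(\bsz)=O\left(\frac{(\ln N)^{\alpha(s-1)-(\alpha-1)/5}}{N^{\alpha}}\right)
 \quad\text{for all }\alpha>1 .
\]
Here $N=pq$ is any large product of two primes with $(\ln p)^{1/5}\le\ln q\le2(\ln p)^{1/5}$. Corollary~\ref{cor:tract} shows that the dimension-independent bound of \cite{EKNO} can be had at the same time. For prime $N$ we improve \eqref{eq:zar} by a factor $\ln\ln N$ (Corollary~\ref{cor:prime}). These are existence results. The vectors can be selected by a criterion that does not involve $\alpha$, but we do not claim that a component-by-component algorithm finds them.

Averaging stops at \eqref{eq:zar} because a hyperbolic cross with parameter $\lambda N/(\ln N)^{s-1}$ contains on average about $\lambda$ non-zero points of the dual lattice. We go further in two steps.

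First, we show that the bulk of the cross contains no such point with roughly the probability predicted by a Poisson law, even when $\lambda$ is a power of $\ln N$. We split the bulk into six chambers and decouple them by the expansion theory of Bourgain and Gamburd \cite{BG}. Using expansion to decouple the two halves of a planar hyperbolic cross is the idea of \cite{MMS}, which is the closest earlier work. Inside a chamber we proceed scale by scale, in the spirit of \cite{PS} and of the constructions of multiplicatively badly approximable real vectors in \cite{Bad,FK}. Correlations within one scale are controlled by a quantitative form of Mautner's phenomenon \cite{Mau} and by C\'ordoba's count of intersecting strips \cite{Cor}.

Second, we must deal with the rest of the cross, near the walls between the chambers. A plain union bound for this part only allows $\lambda$ of order $\ln\ln N$. We use the small prime $q$ and a high moment to show that avoiding the bulk need not make any other frequency more likely by more than a constant factor. This yields the power of $\ln N$.

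Section~\ref{sec:space} recalls the function space. The two steps are carried out in Sections~\ref{sec:poisson} and~\ref{sec:exist}, and the latter ends with the error bounds. The expansion estimate is proved in the appendix.

\medskip

We write $\Z_N$ for the residues modulo $N$, and $\F_p$ if the modulus is a prime $p$. We put $\delta_N(a):=1$ if $N\mid a$ and $\delta_N(a):=0$ otherwise. Further, $y_+:=\max(y,0)$, and $\|y\|$ is the distance from $y$ to the nearest integer. An integer vector is \emph{primitive} if its components have greatest common divisor $1$. From now on, the constants implied by $O$ and $\ll$, the constants $C,C_0,C_1,\dots$, and the meaning of ``large'' depend only on $s$ unless stated otherwise.

\section{The function space and the Zaremba index}\label{sec:space}

Let $\bsgamma=\{\gamma_\setu\}$ be positive weights with $\gamma_\emptyset=1$. For $\bsm\in\Z^s$ with support $\setu=\{j:m_j\neq0\}$ let
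\[
 r(\bsm):=\prod_{j=1}^s\max(1,|m_j|),\qquad r_{\alpha,\bsgamma}(\bsm):=\gamma_\setu^{-1}\,r(\bsm)^\alpha .
\]
The space $E^\alpha_{s,\bsgamma}$ consists of the continuous $1$-periodic functions whose Fourier coefficients give a finite norm $\sup_{\bsm}|\hat f(\bsm)|\,r_{\alpha,\bsgamma}(\bsm)$. By \cite[Theorem 1]{EKNO},
\begin{equation}\label{eq:wce}
 e_{N,s,\alpha,\bsgamma}(\bsz)=\sum_{\bszero\neq\bsm\in\Z^s}\frac{\delta_N(\bsm\cdot\bsz)}{r_{\alpha,\bsgamma}(\bsm)} .
\end{equation}
The vectors $\bsm$ with $\delta_N(\bsm\cdot\bsz)=1$ form the \emph{dual lattice}. The \emph{Zaremba index} $\rho(\bsz,N)$ is the minimum of $r(\bsm)$ over its non-zero elements. We will use the standard estimate
\begin{equation}\label{eq:cross}
 \#\{\bsm\in\Z^s:r(\bsm)\le y\}\ll y\,(\ln(\rme y))^{s-1}\qquad(y\ge1).
\end{equation}

\begin{definition}[Admissible numbers of points]
We call $N$ \emph{admissible} if $N=pq$ with primes $p,q$ such that $(\ln p)^{1/5}\le\ln q\le2(\ln p)^{1/5}$.
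\end{definition}

For large $X$ the interval $[X/2,X]$ contains an admissible number. Indeed, Bertrand's postulate gives a prime $q$ with $1.2\le(\ln q)/(\ln X)^{1/5}\le1.8$, and then a prime $p\in[X/(2q),X/q]$.

\section{Avoiding the bulk of a hyperbolic cross}\label{sec:poisson}

In this section $s\ge3$, $p$ is a large prime, $q$ is an integer with $2\le q\le\exp(2(\ln p)^{1/5})$, and $1\le R\le pq$. We set
\[
 n:=\log_2(pq),\qquad D:=\lceil n^{2/5}\rceil,\qquad K:=2^D,
\]
so that $nq=K^{o(1)}$ and $K=p^{o(1)}$ as $p\to\infty$.

\subsection{Setting and auxiliary results}

For $\bst\in\mathbb N_0^s$ put $|\bst|:=t_1+\dots+t_s$ and
\[
 B_\bst:=\{\bsm\in\Z^s:2^{t_j}\le|m_j|<2^{t_j+1}\text{ for all }j\}.
\]
The \emph{bulk} is the union of the $B_\bst$ over the set $\calT$ of all $\bst$ with
\[
 2^{|\bst|}\le R,\qquad t_j\ge15D\quad(1\le j\le s),\qquad |t_i-t_j|\ge2D\quad(1\le i<j\le3).
\]
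By grouping according to $|\bst|$, the sum of $2^{|\bst|}$ over all $\bst$ with $2^{|\bst|}\le R$ is $O(Rn^{s-1})$. It is $O(Rn^{s-2})$ if one component, or one difference of two components, is prescribed. It is $O(Rn^{s-3})$ if both $t_1-t_2$ and $t_2-t_3$ are prescribed. Using \eqref{eq:cross} in dimension $s-1$ for vectors with a zero component, we get
\begin{equation}\label{eq:rest}
 \#\{\bsm\in\Z^s: r(\bsm)\le R,\ \bsm\text{ not in the bulk}\}\ll RDn^{s-2}.
\end{equation}

Let $\Omega=-\Omega\subseteq\Z_q^s$ have density $\omega:=|\Omega|/q^s$. Let $S(\Omega)$ be the set of primitive vectors in the bulk whose residue modulo $q$ lies in $\Omega$, and put
\[
 \mu(\Omega):=\frac{|S(\Omega)|}{2p},\qquad\theta_\bst:=\frac{\omega\,2^{|\bst|}}{p}.
\]
A cube of $q^s$ integer points contains exactly $\omega q^s$ points with residue in $\Omega$. For $\bst\in\calT$ all $2^{t_j}$ exceed $q$, and covering $B_\bst$ by such cubes gives
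\begin{equation}\label{eq:mu}
 |S(\Omega)\cap B_\bst|\ll p\,\theta_\bst,\qquad \mu(\Omega)\le C_1\,\omega Rn^{s-1}/p .
\end{equation}
We fix a number $\Theta$ and assume that
\begin{equation}\label{eq:Theta}
 \max(1,\ \omega Rn^{s-1}/p)\le\Theta\le c_0D ,
\end{equation}
where $c_0=c_0(s)\in(0,1]$ will be chosen small. No implied constant in this section depends on $c_0$. Note that $\theta_\bst\le1$ for $\bst\in\calT$.

Let $\bsx$ be uniformly distributed on $\F_p^s$. The expectation $\E$ and the norms $\|\cdot\|_1$, $\|\cdot\|_2$ refer to this distribution. By $\E_j$, $\E_{ij}$ and $\E_{123}$ we denote averaging over the indicated components of $\bsx$ only.

A quantity is \emph{negligible} if it is $O(K^{-\kappa})$ for some $\kappa=\kappa(s)>0$, uniformly in all other parameters. The value of $\kappa$ will be decreased a bounded number of times. A negligible quantity stays negligible when multiplied by a fixed power of $nq$. For functions of $\bsx$ we write $f\approx g$ if $\|f-g\|_1$ is negligible, and $f\lesssim g$ if $\|(f-g)_+\|_1$ is negligible.

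For $i\ne j$, $c\in\Z$ and $X\in\mathbb N$ define
\[
 (U_{ij}^cf)(\bsx):=f(\bsx+qc\,x_i\boldsymbol e_j),\qquad A_{ij}^X:=\frac1{2X+1}\sum_{|c|\le X}U_{ij}^c ,
\]
where $\boldsymbol e_j$ is the $j$-th unit vector. The underlying substitution is a bijection that changes only $x_j$, and
\begin{equation}\label{eq:shear}
 U_{ij}^c\,\delta_p(\bsm\cdot\bsx)=\delta_p\big((\bsm+qc\,m_j\boldsymbol e_i)\cdot\bsx\big).
\end{equation}
The shear $\bsm\mapsto\bsm+qc\,m_j\boldsymbol e_i$ preserves primitivity and the residue modulo $q$. We call $f$ \emph{$(ij,X)$-stable} if $\max_{|c|\le X}\|U_{ij}^cf-f\|_2$ is negligible.

Functions that are stable under opposite shears are nearly uncorrelated. The following statement is a variant of \cite[Lemma 4]{MMS}.

\begin{lemma}[Decoupling]\label{lem:cut}
Let $f,g\colon\F_p^s\to[-1,1]$. If $f$ is $(ij,K)$-stable and $g$ is $(ji,K)$-stable, then $\E_{ij}(fg)\approx\E_{ij}f\cdot\E_{ij}g$.
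\end{lemma}
\begin{proof}
See the appendix.
\end{proof}

\subsection{A single chamber}

For a permutation $(i,j,k)$ of $(1,2,3)$, the \emph{chamber} $\calT^{ijk}$ consists of the $\bst\in\calT$ with $t_i>t_j>t_k$. For such $\bst$ let
\[
 S_\bst:=\{\bsm\in S(\Omega)\cap B_\bst:m_k>0\},\qquad\phi_\bst(\bsx):=\sum_{\bsm\in S_\bst}\delta_p(\bsm\cdot\bsx).
\]
Let $f_{ijk}$ be the indicator of the event that $\phi_\bst=0$ for all $\bst\in\calT^{ijk}$, and let $\mu_{ijk}:=\sum_{\bst\in\calT^{ijk}}\E\phi_\bst$. Since $\Omega=-\Omega$, the six numbers $\mu_{ijk}$ add up to $\mu(\Omega)$. By symmetry it suffices to study $\calT^{123}$.

\begin{lemma}\label{lem:box}
Let $\bst\in\calT^{123}$, and let $\calV_\bst$ be the set of primitive $\bsm$ with $m_3>0$ and $|m_j|\le K^72^{t_j}$ for all $j$.
\begin{enumerate}
\item[(a)] Any two distinct elements of $\calV_\bst$ are linearly independent modulo $p$. Hence, for real coefficients $\psi(\bsm)$, the sum $\sum_{\bsm\in\calV_\bst}\psi(\bsm)\delta_p(\bsm\cdot\bsx)$ has mean $\frac1p\sum\psi(\bsm)$ and variance at most $\frac1p\sum\psi(\bsm)^2$. In particular, $\|\phi_\bst\|_2\ll1$.
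\item[(b)] For $1\le i<j\le3$ the function $\phi_\bst$ is $(ij,2^{t_i-t_j}/K)$-stable.
\item[(c)] If $K\le X/2^{t_1-t_2}\le K^2$, then $A_{12}^X\phi_\bst\approx\E\phi_\bst$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The two vectors are not proportional, so one of their $2\times2$ minors is non-zero. Since $s\ge3$, its modulus is at most $2K^{14}2^{t_i+t_j}\le2K^{14}pq/K^{15}<p$. Thus the events $\delta_p(\bsm\cdot\bsx)=1$ are pairwise independent, and each has probability $1/p$.

(b) For $|c|\le2^{t_i-t_j}/K$ the shear in \eqref{eq:shear} moves $m_i$ by at most $2q2^{t_i}/K$. So the symmetric difference of $S_\bst$ and its image is a subset of $\calV_\bst$ with $O(q2^{|\bst|}/K)=O(pq^2/K)$ elements. Now apply (a).

(c) By \eqref{eq:shear}, $A_{12}^X\phi_\bst$ is a sum as in (a), where $\psi(\bsm)$ is the proportion of $|c|\le X$ with $\bsm-qc\,m_2\boldsymbol e_1\in S_\bst$. We have $0\le\psi\ll2^{t_1-t_2}/X\le1/K$ and $\sum\psi(\bsm)=|S_\bst|$. Hence the variance is $O(1/K)$.
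\end{proof}

We divide the chamber into the layers
\[
 \calT_l:=\{\bst\in\calT^{123}:lD\le t_1-t_2<(l+1)D\},\qquad l\ge2 .
\]
The next two lemmas concern the occurrence of two dual vectors in neighbouring layers. In both we fix $l\ge2$ and $\bst,\tlt\in\calT_l\cup\calT_{l+1}\cup\calT_{l+2}$ with $h:=t_2-t_3\le\tilde h:=\tilde t_2-\tilde t_3$. We put
\[
 \Phi=\Phi_{\bst,\tlt}:=\begin{cases}\min(\phi_\bst,\phi_\tlt),&\bst\ne\tlt,\\ (\phi_\bst-1)_+,&\bst=\tlt,\end{cases}
 \qquad X:=K^{l+6},\qquad Y:=2^hX,\qquad A^\square:=A_{12}^XA_{13}^Y .
\]
We first show that a long average in one direction may be replaced by an average in two directions.

\begin{lemma}\label{lem:mautner}
We have $A_{12}^{XK^4}\Phi\approx A_{12}^{XK^4}A^\square\Phi$.
\end{lemma}

\begin{proof}
Let $Z:=2^h/K\ge K$. By Lemma~\ref{lem:box}, $\|\Phi\|_2\ll1$, and $\Phi$ is both $(13,K^2)$-stable and $(23,Z)$-stable.

The unitary operators $U_{12}^1$ and $U_{13}^1$ commute. Write their joint eigenvalues as $(\rme^{2\pi\mathrm i\xi_2},\rme^{2\pi\mathrm i\xi_3})$, and let $\Pi_\calR$ be the orthogonal projection onto the sum of the eigenspaces with $(\xi_2,\xi_3)\in\calR$. On an eigenspace, $A_{1j}^M$ is a scalar of modulus at most $1$ which is both $O(1/(M\|\xi_j\|))$ and $1+O(M\|\xi_j\|)$. Put $v:=1/(XK^3)$. Then $A_{12}^{XK^4}(1-A^\square)$ acts as $O(1/K)$ outside the two sets
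\[
 \calR_1:=\{\|\xi_3\|>1/K\},\qquad\calR_2:=\{\|\xi_2\|\le v,\ 1/(KY)\le\|\xi_3\|\le1/K\}.
\]
It remains to show that $\|\Pi_{\calR_1}\Phi\|_2$ and $\|\Pi_{\calR_2}\Phi\|_2$ are negligible. For $\calR_1$ this holds because $\|\Phi-A_{13}^{K^2}\Phi\|_2$ is negligible and $A_{13}^{K^2}$ acts as $O(1/K)$ there.

For $\calR_2$, direct substitution shows that $U_{23}^c$ maps the eigenspace of $(\xi_2,\xi_3)$ onto that of $(\xi_2+qc\,\xi_3,\xi_3)$. Suppose that $1/(KY)\le\|\xi_3\|\le1/K$, and let $\tau:=q\|\xi_3\|$. The points $\xi_2+qc\,\xi_3$ move around the circle in steps of length $\tau$. The proportion of $c\in\{1,\dots,Z\}$ with $\|\xi_2+qc\,\xi_3\|\le v$ is therefore
\[
 \ll\frac{(1+Z\tau)(1+v/\tau)}{Z}=\frac1Z+\tau+v+\frac{v}{Z\tau}\ll\frac qK ,
\]
where we used $vKY/Z=1/K$. By orthogonality of the eigenspaces, the average of $\|\Pi_{\calR_2}U_{23}^c\Phi\|_2^2$ over these $c$ is $O(q/K)$. Since $\Phi$ is $(23,Z)$-stable, $\|\Pi_{\calR_2}\Phi\|_2$ is negligible.
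\end{proof}

\begin{lemma}\label{lem:strips}
We have $A^\square\Phi\lesssim CD\,\theta_\bst\theta_\tlt$. If $\tilde h\ge h+3$, then $A^\square\Phi\lesssim C\,\theta_\bst\theta_\tlt$.
\end{lemma}

\begin{proof}
The function $\Phi$ is at most the sum of $\delta_p(\bsm\cdot\bsx)\delta_p(\tm\cdot\bsx)$ over the pairs of distinct vectors $(\bsm,\tm)\in S_\bst\times S_\tlt$. Define the slope $\sigma(\bsm):=2^hm_3/m_2$. Then $1/2<|\sigma|<2$ on $B_\bst$, and $|\sigma|<2^{h-\tilde h+1}$ on $B_\tlt$. Split the sum as $\Phi'+\Phi''$, where $\Phi'$ collects the pairs with $|\sigma(\bsm)-\sigma(\tm)|\le1/K$.

\medskip\noindent\textbf{Case 1: close slopes.}
We show that $\E A^\square\Phi'=\E\Phi'$ is negligible. Given $\tm$ and $m_2$, the component $m_3$ is confined to an interval of length $4\cdot2^{t_3}/K$. So there are $O(p^2q^2/K)$ pairs, and those that are linearly independent modulo $p$ contribute $O(q^2/K)$.

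Consider a pair that is dependent modulo $p$. We have $t_2,\tilde t_2\le n/2$ and $t_3,\tilde t_3\le n/3$, so
\[
 |m_2\tilde m_3-m_3\tilde m_2|\le8(pq)^{5/6}<p,
\]
and this minor vanishes. Write $\tilde m_3/m_3=a/b$ with coprime $a,b\ge1$. Then $b$ divides $m_2$ and $m_3$, $a$ divides $\tilde m_2$ and $\tilde m_3$, and $b\tm\equiv a\bsm\pmod p$. If $a,b\le K$, then all components of $b\tm-a\bsm$ have modulus less than $p$. This gives $b\tm=a\bsm$ and so $\bsm=\tm$, which is excluded.

Hence, for one of the two vectors, the second and third components have a common divisor larger than $K$. There are $O(R\sum_{b>K}b^{-2})=O(pq/K)$ such vectors in $B_\bst\cup B_\tlt$. Each has at most one partner, by Lemma~\ref{lem:box}(a). The dependent pairs thus contribute $O(q/K)$.

\medskip\noindent\textbf{Case 2: separated slopes.}
By \eqref{eq:shear}, $A^\square$ averages over the shears $\bsm\mapsto\bsm+q(cm_2+dm_3)\boldsymbol e_1$ with $|c|\le X$ and $|d|\le Y$. They preserve $\sigma$. Let $M$ and $\tilde M$ be the unions of the images of $S_\bst$ and $S_\tlt$ under these shears. Put $W:=2^{t_1-t_2}/q$ and $\tilde W:=2^{\tilde t_1-\tilde t_2}/q$. Then $W\ge1$ and $qK^3\le X/W\le qK^6$. Since $2^{t_3}Y\le2^{t_2}X$, the vectors in $M$ satisfy $|m_1|\le5\cdot2^{t_1}X/W$, so $M\subseteq\calV_\bst$. The same statements hold for $\tilde W$ and $\tilde M$, because $h\le\tilde h$.

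A vector $\bsm\in M$ lies in the image belonging to $(c,d)$ only if
\[
 \Big|c+2^{-h}\sigma(\bsm)\,d-\frac{m_1}{qm_2}\Big|\le2W ,
\]
and similarly for $\tm\in\tilde M$. Subtracting the two conditions leaves $O(2^h\max(W,\tilde W)/|\sigma(\bsm)-\sigma(\tm)|)$ values of $d$. For each of them there are $O(\min(W,\tilde W))$ values of $c$. Therefore
\begin{equation}\label{eq:cordoba}
 A^\square\Phi''\ll\frac{W\tilde W}{X^2}\sum_{\substack{\bsm\in M,\ \tm\in\tilde M\\|\sigma(\bsm)-\sigma(\tm)|>1/K}}\frac{\delta_p(\bsm\cdot\bsx)\,\delta_p(\tm\cdot\bsx)}{|\sigma(\bsm)-\sigma(\tm)|}.
\end{equation}
For integers $|a|\le2K$ let $M_a:=\{\bsm\in M:a\le K\sigma(\bsm)<a+1\}$, and put
\[
 y_a:=\frac{WK}{X}\sum_{\bsm\in M_a}\delta_p(\bsm\cdot\bsx),\qquad\tilde y:=\frac{\tilde W}{X}\sum_{\tm\in\tilde M}\delta_p(\tm\cdot\bsx).
\]
Summing a harmonic series shows that \eqref{eq:cordoba} is $O(D\,\tilde y\max_ay_a)$. If $\tilde h\ge h+3$, the slopes differ by at least $1/4$, and the factor $D$ can be omitted.

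On a cube of side $q$ that meets $M$, the slope varies by $O(q2^{-t_3})=O(1/K)$. Covering by such cubes as in \eqref{eq:mu} gives $|M_a|\ll p\,\theta_\bst X/(WK)$ and $|\tilde M|\ll p\,\theta_\tlt X/\tilde W$. By Lemma~\ref{lem:box}(a), $\E y_a\ll\theta_\bst$ and $\E\tilde y\ll\theta_\tlt$, and all these variables have variance $O(K^{-2})$. As there are $O(K)$ indices $a$, we get $\|\max_a|y_a-\E y_a|\,\|_2\ll K^{-1/2}$. The Cauchy--Schwarz inequality now yields $\tilde y\max_ay_a\lesssim C\theta_\bst\theta_\tlt$, which completes the proof.
\end{proof}

We can now add the layers one at a time.

\begin{proposition}\label{prop:chamber}
If $c_0$ is small enough, then outside a set of negligible probability
\[
 \E_2f_{123}=\exp\big(-\mu_{123}+O(\Theta^2D/n)\big).
\]
\end{proposition}

\begin{proof}
Let $\beta:=\Theta D/n$, so that $1/n\le\beta\ll n^{-1/5}$. Put
\[
 \varphi_l:=\sum_{\bst\in\calT_l}\phi_\bst,\qquad\mu_l:=\E\varphi_l,\qquad\Psi_l:=(\varphi_l+\varphi_{l+1}+\varphi_{l+2}-1)_+ .
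\]
By \eqref{eq:Theta} and the estimates preceding \eqref{eq:rest}, the sum of $\theta_\bst$ over a layer is $O(\beta)$, and it is $O(\beta/n)$ if $t_2-t_3$ is also prescribed. In particular, $\mu_l\le C_2\beta$.

Since the $\phi_\bst$ are non-negative integers, $\Psi_l$ is at most the sum of $\Phi_{\bst,\tlt}$ over the unordered pairs from the three layers, including those with $\bst=\tlt$. There are $O(n^{2s})$ such pairs, so Lemmas~\ref{lem:mautner} and~\ref{lem:strips} give
\begin{equation}\label{eq:Psi}
 A_{12}^{K^{l+10}}\Psi_l\lesssim C(\beta^2+D\beta^2/n)\le2C\beta^2 .
\end{equation}

Let $G_l$ be the indicator of the event that $\varphi_{l'}=0$ for all $l'\ge l$, and let $g_l:=\E_2G_l$. Then $G_l$ is non-decreasing in $l$, $G_2=f_{123}$, and $G_l=1$ for $l>n/D$. The difference $|U_{12}^cG_l-G_l|$ is at most the sum of $|U_{12}^c\phi_\bst-\phi_\bst|$ over the $\bst$ involved. So $G_l$ is $(12,K^{l-1})$-stable by Lemma~\ref{lem:box}(b). Distinguishing whether or not $\varphi_{l+1}+\varphi_{l+2}=0$, we see that
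\begin{equation}\label{eq:bonf}
 0\le G_l-G_{l+1}+G_{l+3}\varphi_l\le G_{l+11}\Psi_l .
\end{equation}

If $G$ is $(12,X)$-stable and $\|f\|_2\ll n^s$, then $\E_2(Gf)\approx\E_2(G\,A_{12}^Xf)$. This follows from $\E_2(Gf)=\E_2(U_{12}^cG\cdot U_{12}^cf)$ and the Cauchy--Schwarz inequality. Lemma~\ref{lem:box}(c) with $X=K^{l+2}$ therefore gives $\E_2(G_{l+3}\varphi_l)\approx\mu_lg_{l+3}$, and \eqref{eq:Psi} gives $\E_2(G_{l+11}\Psi_l)\lesssim2C\beta^2g_{l+11}$. We apply $\E_2$ to \eqref{eq:bonf} and use Markov's inequality. Outside a set of negligible probability we obtain, for all $l\ge2$ and some $\kappa=\kappa(s)>0$,
\begin{equation}\label{eq:rec}
 |g_l-g_{l+1}+\mu_lg_{l+3}|\le2C\beta^2g_{l+11}+K^{-\kappa}.
\end{equation}

Fix $\bsx$ outside this set. We prove $g_l\ge(1-2C_2\beta)g_{l+1}$ by downward induction on $l$; for $l>n/D$ it is trivial. If it holds for all indices larger than $l$, then $g_{l+1}\ge\rme^{-O(\Theta)}$ and
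\[
 g_{l+1}\le g_{l+3}\le g_{l+11}\le(1+O(\beta))\,g_{l+1}.
\]
For small $c_0$ we thus have $K^{-\kappa}\le\beta^2g_{l+1}$, and \eqref{eq:rec} becomes
\[
 g_l=(1-\mu_l+O(\beta^2))\,g_{l+1}.
\]
This completes the induction step, as $\beta\to0$. Multiplying these relations for $2\le l\le n/D$ proves the claim, since $\beta^2n/D=\Theta^2D/n$.
\end{proof}

\subsection{Combining the six chambers}

\begin{theorem}[Poisson-type estimate]\label{thm:poisson}
There are $c_0,C_0>0$, depending only on $s$, with the following property. If $p$ is large and \eqref{eq:Theta} holds, then the probability $P(\Omega)$ that $\bsm\cdot\bsx\not\equiv0\pmod p$ for all $\bsm\in S(\Omega)$ satisfies
\[
 |\ln P(\Omega)+\mu(\Omega)|\le C_0\,\Theta^2D/n .
\]
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:box}(b), $f_{ijk}$ is $(ij,K)$-, $(ik,K)$- and $(jk,K)$-stable. Put $F_1:=f_{123}f_{132}$ and $F_2:=f_{213}f_{231}$. Lemma~\ref{lem:cut} for the indices $1,2$ gives
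\begin{equation}\label{eq:cut1}
 P(\Omega)=\E(F_1f_{312}\cdot F_2f_{321})\approx\E\big(\E_{12}(F_1f_{312})\cdot\E_{12}(F_2f_{321})\big).
\end{equation}

The function $u:=\E_{13}F_1$ does not depend on $x_1$, so it is invariant under $U_{21}^c$. By Lemma~\ref{lem:cut} again,
\[
 \E(u^2)=\E(F_1u)\approx\E(\E_{12}F_1\cdot\E_{12}u)=\E\big((\E_{123}F_1)^2\big).
\]
As $\E_{123}F_1$ is an orthogonal projection of $u$, it follows that $u\approx\E_{123}F_1$.

Next let $v$ be any function with values in $[-1,1]$ that depends on neither $x_1$ nor $x_2$. Then $f_{312}v$ is $(31,K)$-stable, uniformly in $v$. Lemma~\ref{lem:cut} for the indices $1,3$ gives
\[
 \E(F_1f_{312}v)\approx\E\big(u\,\E_{13}(f_{312}v)\big)=\E(uf_{312}v)\approx\E(\E_{123}F_1\cdot\E_{12}f_{312}\cdot v).
\]
We take for $v$ the sign of $\E_{12}(F_1f_{312})-\E_{123}F_1\cdot\E_{12}f_{312}$, and then apply Lemma~\ref{lem:cut} for the indices $2,3$. This yields
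\[
 \E_{12}(F_1f_{312})\approx\E_{123}F_1\cdot\E_{12}f_{312}\approx\E_1\big(\E_{23}f_{123}\cdot\E_{23}f_{132}\big)\cdot\E_{12}f_{312}.
\]

On the right, every $f_{ijk}$ is averaged over $x_j$. By Proposition~\ref{prop:chamber} and symmetry, $\E_jf_{ijk}$ differs negligibly in $\|\cdot\|_1$ from a function whose values all lie in $[0,1]$ and are of the form $\exp(-\mu_{ijk}+O(\Theta^2D/n))$. Further averaging preserves this property. We treat the second factor in \eqref{eq:cut1} in the same way and find
\[
 P(\Omega)=\exp\big(-\mu(\Omega)+O(\Theta^2D/n)\big)+O(K^{-\kappa}).
\]
The first term is at least $\rme^{-O(\Theta)}$, and $\Theta^2D/n\ge1/n$. For small $c_0$ the second term is therefore absorbed.
\end{proof}

\section{The existence of improved lattice rules}\label{sec:exist}

Let $s\ge3$ and let $N=pq$ be admissible and large. We keep the notation of Section~\ref{sec:poisson}, so that $n=\log_2N$, and choose
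\[
 \lambda:=\eta\,n^{1/5},\qquad R:=\frac{\lambda N}{n^{s-1}},\qquad k:=\lceil n^{1/5}\rceil .
\]
Here $\eta=\eta(s)\in(0,1]$ is so small that $k\lambda\le c_0D$ and $\rme^{C_1\lambda}\le\sqrt q$. With this choice \eqref{eq:mu} reads $\mu(\Omega)\le C_1\omega q\lambda$. We write $\gcd(\bsm,N)$ for $\gcd(m_1,\dots,m_s,N)$.

\subsection{A distribution on generating vectors}

The following distribution lives on vectors with a large Zaremba index. For averaging \eqref{eq:wce} it is nevertheless as good as the uniform distribution, up to a constant factor.

\begin{theorem}\label{thm:measure}
There is a probability measure $\nu$ on $\Z_N^s$ such that
\begin{enumerate}
\item[(a)] $\rho(\bsz,N)>R$ for every $\bsz$ in the support of $\nu$;
\item[(b)] $\nu\{\bsz:\delta_N(\bsm\cdot\bsz)=1\}\ll\gcd(\bsm,N)/N$ for every $\bsm\in\Z^s$;
\item[(c)] $\nu\{\bsz\}\le2\sqrt q\,N^{-s}$ for every $\bsz$.
\end{enumerate}
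\end{theorem}

\begin{proof}
By the Chinese remainder theorem we identify $\bsz$ with a pair $(\bsx,\bsw)\in\F_p^s\times\F_q^s$. For $\bsw\ne\bszero$ let $\bsw^\perp\subset\F_q^s$ be the hyperplane orthogonal to $\bsw$. Define
\[
 F(\bsx,\bsw):=\begin{cases}\rme^{\mu(\bsw^\perp)},&\text{if }\delta_p(\bsm\cdot\bsx)=0\text{ for all }\bsm\in S(\bsw^\perp),\\0,&\text{otherwise.}\end{cases}
\]
Then $F\le\sqrt q$. Moreover, $F(\bsx,\bsw)>0$ exactly when the dual lattice of $\bsz$ contains no primitive vector of the bulk. Theorem~\ref{thm:poisson} with $\Theta=\lambda$ gives $\E F(\cdot,\bsw)=1+O(n^{-1/5})$.

For $\bsa\in\F_q^s$, including $\bsa=\bszero$, put
\[
 \calW_\bsa:=\{\bsw\ne\bszero:\bsa\cdot\bsw=0\},\qquad Z_\bsa(\bsx):=\frac1{|\calW_\bsa|}\sum_{\bsw\in\calW_\bsa}F(\bsx,\bsw).
\]
We estimate the $k$-th moment of $Z_\bsa$. For $\bsw_1,\dots,\bsw_k\in\calW_\bsa$, apply Theorem~\ref{thm:poisson} to $\Omega=\bigcup_i\bsw_i^\perp$ with $\Theta=k\lambda$. Since $\Theta^2D/n\le4k$ and $\mu$ is additive on disjoint sets,
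\[
 \E\prod_{i=1}^kF(\cdot,\bsw_i)\le\rme^{4C_0k}\prod_{i=1}^k\exp\Big(\mu\Big(\bsw_i^\perp\cap\bigcup_{j<i}\bsw_j^\perp\Big)\Big).
\]
The $i$-th factor in the last product is always at most $\sqrt q$. If $\bsw_i$ is not proportional to an earlier $\bsw_j$, the set in it has density at most $k/q^2$, and the factor is at most $\exp(C_1k\lambda/q)\le2$.

Now let the $\bsw_i$ be independent and uniform on $\calW_\bsa$. Since $s\ge3$, the conditional probability that $\bsw_i$ is proportional to an earlier vector is at most $k(q-1)/(q^{s-1}-1)\le k/q$. Averaging successively over $\bsw_k,\dots,\bsw_1$ gives
\[
 \E Z_\bsa^k\le\rme^{4C_0k}(2+k/\sqrt q)^k\le(3\rme^{4C_0})^k .
\]
Put $C_3:=3\rme^{4C_0+2s+2}$. As $\ln q\le2k$, Markov's inequality shows that $Z_\bsa>C_3$ has probability at most $q^{-s-1}$. Hence the set
\[
 \calX:=\{\bsx:Z_\bsa(\bsx)\le C_3\text{ for all }\bsa\in\F_q^s\}
\]
has probability at least $1-1/q$.

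Let $\nu_0$ give the mass $F(\bsx,\bsw)/(p^s(q^s-1))$ to each pair with $\bsx\in\calX$ and $\bsw\ne\bszero$, and no mass to other pairs. Its total mass is $1+O(n^{-1/5})+O(q^{-1/2})=1+o(1)$. For any $\bsm\in\Z^s$, with residue $\bsa$ modulo $q$, we have
\begin{equation}\label{eq:spread}
 \nu_0\{\delta_N(\bsm\cdot\bsz)=1\}=\frac{|\calW_\bsa|}{q^s-1}\,\E\big(\mathbf 1_\calX\,Z_\bsa\,\delta_p(\bsm\cdot\bsx)\big)\le C_3\,\frac{\gcd(\bsm,N)}{N}.
\end{equation}

We claim that $\nu_0\{\rho(\bsz,N)\le R\}=o(1)$. Let $\bsz$ be in the support of $\nu_0$, and let $\bsm\ne\bszero$ be a dual vector with $r(\bsm)\le R$. Put $b:=\gcd(\bsm,N)$.

If $b=1$, we may divide $\bsm$ by the greatest common divisor of its components and so assume that it is primitive. It then lies outside the bulk. By \eqref{eq:rest} and \eqref{eq:spread}, this case has mass $O(\lambda D/n)=o(1)$.

If $b\in\{q,p,N\}$, write $\bsm=b\bsm'$. Either $\bsm'$ has a single non-zero component, of modulus at most $R/b$, or $r(\bsm')\le R/b^2$. By \eqref{eq:cross} and \eqref{eq:spread}, this case has mass
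\[
 \ll\frac bN\Big(\frac Rb+\frac{Rn^{s-1}}{b^2}\Big)\le\frac RN+\frac\lambda q=o(1).
\]
This proves the claim. We obtain $\nu$ by restricting $\nu_0$ to $\{\rho(\bsz,N)>R\}$ and normalizing, which multiplies all masses by $1+o(1)$.
\end{proof}

\subsection{Error convergence behavior}

We arrive at the main result.

\begin{theorem}[Main result]\label{thm:main}
Let $s\ge3$. There are positive constants $c_s$, $N_0(s)$ and $C_{s,\alpha}$ such that for every admissible $N\ge N_0(s)$ there is a vector $\bsz\in\Z_N^s$ with
\[
 \rho(\bsz,N)\ge c_s\,\frac{N}{(\ln N)^{s-6/5}}
\]
and, simultaneously for all $\alpha>1$ and all positive weights $\bsgamma$,
\[
 e_{N,s,\alpha,\bsgamma}(\bsz)\le C_{s,\alpha}\Big(\max_{\emptyset\neq\setu\subseteq\{1,\dots,s\}}\gamma_\setu\Big)\frac{(\ln N)^{\alpha(s-1)-(\alpha-1)/5}}{N^\alpha}.
\]
At least $\frac14N^s\exp(-(\ln N)^{1/5})$ vectors have these properties.
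\end{theorem}

\begin{proof}
For $\bsz$ with $\rho(\bsz,N)>R$ define the quality function
\[
 V(\bsz):=\sum_{r(\bsm)>R}\delta_N(\bsm\cdot\bsz)\,\psi\Big(\frac{r(\bsm)}R\Big),\qquad\psi(y):=\frac1{y\,(\ln(\rme y))^{s+1}} .
\]
It involves neither $\alpha$ nor $\bsgamma$. The number $N$ has four divisors $b$, and $r(b\bsm)\ge b\,r(\bsm)$ for $\bsm\ne\bszero$. So by \eqref{eq:cross} the sum of $\gcd(\bsm,N)$ over all $\bsm\ne\bszero$ with $r(\bsm)\le y$ is $O(y(\ln(\rme y))^{s-1})$. Splitting into the ranges $2^jR<r(\bsm)\le2^{j+1}R$ and using Theorem~\ref{thm:measure}(b), we get
\[
 \int V\,\mathrm d\nu\ll\sum_{j\ge0}\frac{1}{2^j(j+1)^{s+1}}\cdot\frac{2^jR\,(n+j)^{s-1}}{N}\ll\lambda .
\]
Hence $V(\bsz)\ll\lambda$ on a set of $\nu$-measure at least $1/2$. By Theorem~\ref{thm:measure}(c), this set has at least $N^s/(4\sqrt q)\ge\frac14N^s\exp(-(\ln N)^{1/5})$ elements.

Let $\bsz$ be one of them. The bound on the Zaremba index follows from $\rho(\bsz,N)>R$. For $\alpha>1$ the quotient $y^{-\alpha}/\psi(y)$ is bounded on $[1,\infty)$. Thus, with constants depending on $s$ and $\alpha$,
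\[
 \sum_{\bsm\ne\bszero}\frac{\delta_N(\bsm\cdot\bsz)}{r(\bsm)^\alpha}\ll\frac{V(\bsz)}{R^{\alpha}}\ll\frac{n^{\alpha(s-1)}}{\lambda^{\alpha-1}N^\alpha}.
\]
The error bound now follows from \eqref{eq:wce}.
\end{proof}

\begin{remark}
Since $R>p>q$, the condition $\rho(\bsz,N)>R$ forces every $z_j$ to be coprime to $N$. For such vectors, \cite[Proposition 1]{EKNO} shows that the frequencies outside $(-N,N)^s$ contribute at most $(1+4\zeta(\alpha))^sN^{-\alpha}$ to the unweighted error. One may therefore truncate $V$ to this cube and minimize it over the vectors with $\rho(\bsz,N)>R$. This finite search does not use $\alpha$, and its result satisfies the bounds of Theorem~\ref{thm:main}.
\end{remark}

The improvement is compatible with dimension-independent bounds. As in \cite{EKNO}, we write $\bsgamma^\alpha:=\{\gamma_\setu^\alpha\}$ and $\tilde\gamma_j:=\max_{\setv\subseteq\{1,\dots,j-1\}}\gamma_{\setv\cup\{j\}}/\gamma_\setv$. The condition $\sum_j\tilde\gamma_j<\infty$ used there implies the hypothesis below.

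\begin{corollary}\label{cor:tract}
Let $s_0\ge3$, and let the weights satisfy $\sum_{j\ge1}\tilde\gamma_j^\tau<\infty$ for every $\tau>1$. For every admissible $N\ge N_0(s_0)$ and every $s\ge s_0$ there is a $\bsz\in\Z_N^s$ with the following properties. Its first $s_0$ components satisfy the bounds of Theorem~\ref{thm:main} in dimension $s_0$. For all $\alpha>1$ and $\delta>0$,
\[
 e_{N,s,\alpha,\bsgamma^\alpha}(\bsz)\le C(s_0,\alpha,\bsgamma,\delta)\,N^{-\alpha+\delta},
\]
with a constant independent of $s$ and $N$.
\end{corollary}

\begin{proof}
In this proof implied constants depend only on $s_0$. Write $\bsz=(\bsz',\bsz'')$, where $\bsz'\in\Z_N^{s_0}$ has the distribution $\nu$, and $\bsz''$ is independent and uniform. For $\bsm=(\bsm',\bsm'')$ let $b:=\gcd(\bsm'',N)$, with $b=N$ if $s=s_0$. Then $\bsm''\cdot\bsz''$ is uniform on the multiples of $b$ in $\Z_N$. Theorem~\ref{thm:measure}(b), applied to $(N/b)\bsm'$, shows that $\delta_N(\bsm\cdot\bsz)=1$ has probability
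\[
 \frac bN\,\nu\{b\mid\bsm'\cdot\bsz'\}\ll\frac bN\cdot\frac{\gcd(\bsm',b)}{b}=\frac{\gcd(\bsm,N)}{N}.
\]
Since $\gamma_\setu\le\prod_{j\in\setu}\tilde\gamma_j$, the mean of $e_{N,s,\tau,\bsgamma^\tau}(\bsz)$ for $\tau>1$ is
\[
 \ll\frac1N\sum_{b\mid N}\sum_{\bsm\ne\bszero}\frac{b}{r_{\tau,\bsgamma^\tau}(b\bsm)}\le\frac4N\prod_{j\ge1}\big(1+2\zeta(\tau)\tilde\gamma_j^\tau\big)<\infty .
\]
Let $\tau_i:=1+1/i$ for $i\ge1$. With probability at least $3/4$, for every $i$ the error with $\tau=\tau_i$ is at most $2^{i+2}$ times its mean. This event meets the event of probability at least $1/2$ from the proof of Theorem~\ref{thm:main}; take $\bsz$ in both. Given $\alpha$ and $\delta$, choose $\tau=\tau_i\le\alpha$ with $\alpha/\tau\ge\alpha-\delta$. The claim follows from $e_{N,s,\alpha,\bsgamma^\alpha}(\bsz)\le e_{N,s,\tau,\bsgamma^\tau}(\bsz)^{\alpha/\tau}$.
\end{proof}

For a prime number of points, Theorem~\ref{thm:poisson} alone extends the prime case of the main theorem of \cite{MMS} to all dimensions.

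\begin{corollary}\label{cor:prime}
For $s\ge3$ and every large prime $p$ there is a $\bsz\in\Z_p^s$ with $\rho(\bsz,p)\gg p\ln\ln p/(\ln p)^{s-1}$.
\end{corollary}

\begin{proof}
In Section~\ref{sec:poisson} take $q=2$, $\Omega=\Z_2^s$, $\Theta=(\ln n)/(2C_1)$ and $R=\Theta p/n^{s-1}$. By \eqref{eq:mu} and Theorem~\ref{thm:poisson}, $P(\Omega)\ge\frac12n^{-1/2}$. By \eqref{eq:rest}, the probability that the dual lattice of $\bsx$ contains a primitive vector outside the bulk with $r(\bsm)\le R$ is $O(\Theta D/n)=o(n^{-1/2})$. So for some $\bsx$ the dual lattice has no primitive vector with $r(\bsm)\le R$. As $R<p$, it then has no non-zero vector with $r(\bsm)\le R$.
\end{proof}

\section{Conclusion}

The exponents in \eqref{eq:bak} and \eqref{eq:zar} are not optimal for rank-$1$ lattice rules in any dimension $s\ge3$, and they can be improved without knowing the smoothness or the weights. The results are asymptotic, and the threshold $N_0(s)$ given by the proof is far beyond practical values of $N$. The saving $1/5$ comes from the requirement $\Theta^2D/n\ll k$, where $k\asymp\lambda$ and $\Theta\asymp D\asymp\lambda^2$. We do not expect it to be sharp, and a gap to the lower bound $N^{-\alpha}(\ln N)^{s-1}$ remains. We also leave open whether a power of $\ln N$ can be saved for prime $N$, for powers of two, or by a component-by-component algorithm.

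\section*{Appendix}

\subsection*{The proof of Lemma~\ref{lem:cut}}

We follow the scheme of \cite{BG}; it is applied to a growing set of generators in a similar way in \cite{MMS}. Let $G:=\SL_2(\F_p)$. Norms of measures refer to counting measure. We use the following result.

\medskip\noindent\textbf{Flattening} \cite[Proposition 2]{BG}.
\emph{For $0<\vartheta<3/4$ there is an $\epsilon>0$ such that the following holds for all large $p$. Let $\chi$ be a symmetric probability measure on $G$ with $\|\chi\|_\infty<p^{-\vartheta}$, $\|\chi\|_2>p^{-3/2+\vartheta}$, and $(\chi*\chi)(H)<p^{-\vartheta}$ for every proper subgroup $H$. Then $\|\chi*\chi\|_2<p^{-\epsilon}\|\chi\|_2$.}

\medskip

We also use two classical facts. By Dickson's classification, every proper subgroup of $G$ has a subgroup of index at most $120$ that fixes a point of $\mathbb P^1(\F_{p^2})$. By a theorem of Frobenius, every non-trivial irreducible representation of $G$ has dimension at least $(p-1)/2$.

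\begin{proof}
Since $q\ge2$, the matrices $u=\left(\begin{smallmatrix}1&q\\0&1\end{smallmatrix}\right)$ and $\bar u=\left(\begin{smallmatrix}1&0\\q&1\end{smallmatrix}\right)$ freely generate a free group $\Gamma$. Let $a$ and $\bar a$ be the uniform probability measures on $\{u^c:|c|\le K\}$ and $\{\bar u^c:|c|\le K\}$. They act on $\ell^2(\Gamma)$ by left convolution as self-adjoint contractions.

Let $\Pi$ be the projection onto the functions supported on the reduced words that do not begin with $u^{\pm1}$. The translates of this set by the $u^c$ are disjoint, and so are the translates of its complement by the $\bar u^c$. Hence, in operator norm,
\[
 \|a\bar a\|\le\|a\Pi\|+\|(1-\Pi)\bar a\|\le2(2K+1)^{-1/2}.
\]
Let $L:=\lfloor\ln p/(100\ln K)\rfloor$, and let $\chi$ be the $L$-th convolution power of the symmetric measure $a*\bar a*\bar a*a$. On $\Gamma$, all point masses of $\chi*\chi$ are at most $(2/K)^L\le p^{-1/200}$. The elements in its support have word length at most $8LK$. They and their inverses have matrix norm at most $(1+qK)^{8L}\le p^{0.16}$.

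Let $B\le G$ be the stabilizer of a point of $\mathbb P^1(\F_{p^2})$. Suppose that two elements of this support reduce modulo $p$ into $B$. The trace of their commutator is congruent to $2$ and has modulus at most $2p^{0.64}$, so it equals $2$. The two matrices then have a common eigenvector in $\mathbb C^2$. They thus generate a solvable subgroup of a free group, and so they commute. In a free group, the centralizer of an element $g\ne1$ is cyclic, and $g^j$ has word length at least $|j|$. Therefore at most $16LK+1=p^{o(1)}$ elements of the support reduce into $B$.

From now on we regard the measures as measures on $G$. By the above and by symmetry,
\[
 \chi(gB)^2\le(\chi*\chi)(B)\le p^{-1/250}\qquad\text{for all }g\in G.
\]
With $\vartheta:=1/600$, Dickson's classification gives $\chi(gH)<p^{-\vartheta}$ for all $g$ and all proper subgroups $H$, including the trivial one. All convolution powers of $\chi$ inherit this bound. By repeated flattening there is an absolute constant $J$ such that the $J$-th convolution power $\chi'$ of $\chi$ has $\|\chi'\|_2\le p^{-3/2+\vartheta}$.

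For a non-trivial irreducible unitary representation $\pi$ of $G$, Plancherel's formula gives
\[
 \|\pi(a)\pi(\bar a)\|^{4LJ}=\|\pi(\chi')\|^2\le\frac{2\,|G|\,\|\chi'\|_2^2}{p-1}\le p^{-1/2}.
\]
Consequently $\|\pi(a)\pi(\bar a)\|\le K^{-1/J}$.

Finally, fix all components of $\bsx$ except $x_i$ and $x_j$. The operators $A_{ij}^K$ and $A_{ji}^K$ are the images of $\bar a$ and $a$ under the permutation representation of $G$ on $\F_p^2$. The orbits of $G$ are $\{\bszero\}$ and its complement. Splitting off the invariant parts of $f$ and $g$, we obtain
\[
 \E_{ij}\big(A_{ij}^Kf\cdot A_{ji}^Kg\big)=\E_{ij}f\cdot\E_{ij}g+O(p^{-2}+K^{-1/J}).
\]
By stability, $A_{ij}^Kf\approx f$ and $A_{ji}^Kg\approx g$, and the lemma follows.
\end{proof}

\end{document}
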